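\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\def\vc{\mathrm{VC}}
\def\lcs{\mathrm{LCS}}
\def\ucs{\mathrm{UCS}}
\def\F{\mathcal F}
\def\G{\mathcal G}

\begin{document}

\title{Unlabeled Compression Schemes Exceeding the VC-dimension by a Constant Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
P\'alv\"olgyi and Tardos found a family of VC-dimension $2$ that has no unlabeled compression scheme of size $2$, and asked whether the gap between the two parameters can be arbitrarily large.
We show that it can grow linearly: for every $d$ we give an explicit family of VC-dimension $d$ whose unlabeled compression schemes all have size more than $\frac{159}{158}d-2$.
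We also prove that labels and side information can be removed from any compression scheme at the cost of a constant factor.
Thus our lower bound has the right order of magnitude if and only if the sample compression conjecture holds.
Finally, we disprove the conjecture of P\'alv\"olgyi and Tardos that a linear gap is attained by the joins of their example.
\end{abstract}

\section{Introduction}

A compression scheme replaces a labeled sample by a few of its points, from which all the labels can be recovered.
This paper is about how many more points than the VC-dimension may be needed when the labels of the retained points are not stored.

Throughout, $\F$ is a nonempty family of functions $B\to\{0,1\}$ on a finite domain $B$.
A restriction $g=f|_S$ with $f\in\F$ and $S\subseteq B$ is called a \emph{partial function} of $\F$, or a \emph{sample}.

\begin{defi}[Vapnik and Chervonenkis \cite{VC}]
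A set $S\subseteq B$ is \emph{shattered} if all the $2^{|S|}$ functions $S\to\{0,1\}$ are partial functions of $\F$.
The largest size of a shattered set is the \emph{VC-dimension} $\vc(\F)$.
\end{defi}

\begin{defi}[Littlestone and Warmuth \cite{LW}]
A \emph{labeled compression scheme} of size $k$ consists of two maps.
The first one, $\alpha$, sends each sample $g$ to a restriction of $g$ to at most $k$ points.
The second one, $\beta$, sends $\alpha(g)$ to a function $B\to\{0,1\}$ that extends $g$.
The least possible $k$ is denoted by $\lcs(\F)$.
In a scheme with $s$ bits of \emph{side information}, $\alpha(g)$ also includes a string from $\{0,1\}^s$.
\end{defi}

The \emph{sample compression conjecture} \cite{FW,W} asks for labeled schemes of size $O(d)$ for all families of VC-dimension $d$.
Moran and Yehudayoff \cite{MY} gave schemes with $2^{O(d)}$ points and bits of side information.
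Very recently, Cai et al.\ \cite[Theorem 1.1]{Cai} proved that every family of VC-dimension $d\ge2$ has a labeled scheme of size $O(d^2\log^2d)$ with $O(d\log^2d)$ bits of side information.

\begin{defi}[see Kuzmin and Warmuth \cite{KW}]
In an \emph{unlabeled compression scheme} $(\alpha,\beta)$ of size $k$, $\alpha(g)$ is just a set of at most $k$ points from the domain of the sample $g$, and $\beta(\alpha(g)):B\to\{0,1\}$ must extend $g$.
The least possible $k$ is denoted by $\ucs(\F)$.
\end{defi}

We say that $\alpha$ \emph{keeps} the set $\alpha(g)$ and that $\beta$ \emph{decodes} it.
No side information is allowed here, and the decoded function does not have to belong to $\F$.

Counting the subsets of a shattered set shows that $\ucs(\F)\ge\vc(\F)$, and Kuzmin and Warmuth \cite{KW} conjectured that equality always holds.
This is true for families that attain the Sauer--Shelah bound \cite{CCMW}.
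P\'alv\"olgyi and Tardos \cite{PT} refuted the conjecture by proving that Warmuth's family $C_5$ has VC-dimension $2$, while $\ucs(C_5)=3$.
They asked whether $\ucs(\F)-\vc(\F)$ is bounded.
As far as we know, no difference larger than $1$ has been obtained since.

Let $u(d)$ be the supremum of $\ucs(\F)$ over all families of VC-dimension $d$.
We show that
\[
\frac{159}{158}\,d-2<u(d)=O(d^2\log^2d).
\]
The lower bound is our main result, and it is proved in Section \ref{sec:lower}.
In Section \ref{sec:upper} we turn any labeled scheme with $k$ points and $k$ bits of side information into an unlabeled scheme of size $250k$.
Together with \cite{Cai}, this gives the upper bound.
We could not decide whether $u(d)=O(d)$; the same reduction shows that this statement is equivalent to the sample compression conjecture.
In Section \ref{sec:further} we answer the questions on joins listed at the end of \cite{PT}.

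\section{Lower bound for modified joins of $W_6$}\label{sec:lower}

Our building block is the family $W_6$ from \cite{PT}.
Its domain is $V=\mathbb Z_5\cup\{\infty\}$, and it consists of the characteristic functions of the ten sets
\[
\{i-1,i,i+1\}\quad\text{and}\quad\{i-1,\infty,i+1\}\qquad(i\in\mathbb Z_5).
\]
The family $C_5$ is its restriction to $\mathbb Z_5$.
We call these ten sets \emph{1-triples}.
Their complements, the \emph{0-triples}, are exactly the other ten triples of $V$.

Every pair of points lies in two 1-triples and in two 0-triples.
It follows that on any triple $A$, seven of the eight functions are partial functions of $W_6$.
The missing one is constant.
We call it the \emph{forbidden} function on $A$ and denote its value by $\sigma(A)$, so $\sigma(A)=0$ for 1-triples and $\sigma(A)=1$ for 0-triples.
It also follows that for each $x\in V$, the pairs that form a 1-triple with $x$ are the edges of a $2$-regular graph on five points, that is, of a pentagon.

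\begin{lem}\label{lem:pentagon}
For every $x\in V$ and every $h:V\to\{0,1\}$, at least two of the ten pairs $\{y,z\}\subseteq V\setminus\{x\}$ satisfy $h(y)=h(z)=\sigma(\{x,y,z\})$.
\end{lem}
\begin{proof}
Suppose that $h$ is $1$ on $a$ vertices of the pentagon of $x$.
Let $e_j$ be the number of edges on both ends of which $h$ equals $j$.
Summing the degrees over each of the two classes gives $e_0-e_1=5-2a$.
We are counting the edges spanned by the 0's and the non-edges spanned by the 1's, and their number is
\[
e_0+\binom a2-e_1=2+\frac{(a-2)(a-3)}2\ge2.\qedhere
\]
\end{proof}

\begin{defi}
Let $0\le b<n$, and let $B$ be the union of disjoint copies $V_1,\dots,V_n$ of $V$.
The family $\F(n,b)$ consists of the functions $B\to\{0,1\}$ that are constant on at most $b$ of the copies and belong to $W_6$ on each of the other copies.
\end{defi}

Only $12$ functions occur on a copy, so a shattered set has at most three points in each copy.
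A function defined on at most three points of each copy is a partial function of $\F(n,b)$ exactly if it is the forbidden function on a triple in at most $b$ copies.
Hence \emph{a set is shattered if and only if it has at most three points in each copy, and exactly three in at most $b$ copies}.
In particular, $\vc(\F(n,b))=2n+b$.

\begin{thm}\label{thm:main}
Let $n\ge1$ and $0\le t\le n/53$ be integers, and let $\F=\F(n,n-t-1)$.
Then
\[
\vc(\F)=3n-t-1\qquad\text{and}\qquad\ucs(\F)=3n.
\]
\end{thm}

For $n=1$ this family is $W_6$ itself.
To prove the lower bound, we take a random set $S$ with three points in each copy.
A scheme of size less than $3n$ may use all subsets of $S$ but one.
We show that too many of these subsets are wasted on functions that are close to being forbidden in every copy.
The source of the waste is that a scheme has no freedom to spare on shattered sets.
This is expressed by the next lemma; similar bijections are studied for maximum and ample families in \cite{KW,CCMW}.

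\begin{lem}\label{lem:rigid}
Let $(\alpha,\beta)$ be an unlabeled compression scheme for a family, and let $Z$ and $T$ be disjoint sets whose union is shattered.
For every $\tau:T\to\{0,1\}$ there is exactly one set $Y$ with $Z\subseteq Y\subseteq Z\cup T$ and $\beta(Y)|_T=\tau$.
\end{lem}
\begin{proof}
Distinct functions on $Z\cup T$ are compressed to distinct subsets of $Z\cup T$, and there are as many functions as subsets.
So $Y\mapsto\beta(Y)|_{Z\cup T}$ is a bijection from the subsets to the functions, and exactly $2^{|Z|}$ subsets $Y$ have $\beta(Y)|_T=\tau$.
By induction on $|Z|$, each proper subset of $Z$ occurs as $Y\cap Z$ for exactly one of them.
This leaves one with $Y\cap Z=Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $b=n-t-1$.
We have already computed the VC-dimension.

To see that $\ucs(\F)\le3n$, we treat the copies separately.
If the 1's of the sample in a copy contain a 0-triple, then the sample is constant $1$ on this copy, and we keep such a triple.
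Otherwise we keep the 1's.
There are at most three of them: a pentagon has no triangle, so any four points contain a 0-triple.
We decode a 0-triple as the constant $1$ function, and any other set as its characteristic function.

Now assume that $(\alpha,\beta)$ is a scheme of size less than $3n$.
Call a subset of $B$ \emph{small} if it has fewer than $3n$ points, and extend $\beta$ arbitrarily to all small sets.
Fix a linear order on $B$ and a point $x_i\in V_i$ for each $i\in[n]=\{1,\dots,n\}$.
Choose pairs $T_i\subseteq V_i\setminus\{x_i\}$ uniformly and independently at random, and let
\[
S_i=T_i\cup\{x_i\},\qquad \sigma_i=\sigma(S_i),\qquad T=\bigcup_iT_i,\qquad S=\bigcup_iS_i.
\]
A \emph{pattern} is a sequence $\pi=(\pi_1,\dots,\pi_n)$ with $\pi_i\in\{00,01,10,11\}$.
Let $\tau_\pi:T\to\{0,1\}$ be the function whose two values on $T_i$ are obtained by adding $\sigma_i$ modulo $2$ to the two bits of $\pi_i$.
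For any choice of the pairs, every function on $T$ is $\tau_\pi$ for exactly one $\pi$.
For $I\subseteq[n]$ write $Z_I=\{x_i:i\in I\}$, and define the random variable
\[
m(I,\pi)=\bigl|\{Y\text{ small}: Z_I\subseteq Y\subseteq Z_I\cup T,\ \beta(Y)|_T=\tau_\pi\}\bigr|.
\]
Each of the $8^n-1$ small subsets of $S$ is counted in exactly one $m(I,\pi)$.

Let $\Pi$ be the set of patterns with more than $b$ entries equal to $00$.
A function on $S$ that extends $\tau_\pi$ can be forbidden on $S_i$ only if $\pi_i=00$.
So for $\pi\notin\Pi$, all the $2^n$ extensions of $\tau_\pi$ to $S$ are partial functions of $\F$.
These $8^n-2^n|\Pi|$ samples are compressed to distinct small subsets of $S$, none of which is counted in an $m(I,\pi)$ with $\pi\in\Pi$.
Only $2^n|\Pi|-1$ small subsets remain.
Taking expectations, we get
\begin{equation}\label{eq:deficit}
\sum_{I\subseteq[n]}\ \sum_{\pi\in\Pi}\bigl(1-\mathbb E\,m(I,\pi)\bigr)\ge1.
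\end{equation}

Next we bound a single term.
Fix $I$ and $\pi$, and let $G=\{i\in I:\pi_i=00\}$ and $H=I\setminus G$.
We claim that
\begin{equation}\label{eq:term}
1-\mathbb E\,m(I,\pi)\le\sum_{\substack{N\subseteq G\\|H|+|N|>b}}(4/5)^{|N|}(1/5)^{|G\setminus N|}.
\end{equation}
We prove this conditioned on any choice of the pairs $T_i$ with $i\notin G$.
Denote their union by $T'$, and for $M\subseteq G$ put $T^M=T'\cup\bigcup_{i\in M}T_i$.
Let $f(M)$ be the expected number of small sets $Y$ such that $Z_I\subseteq Y\subseteq Z_I\cup T^M$ and $\beta(Y)$ agrees with $\tau_\pi$ on $T^M$.
We need a lower bound on $f(G)$.
The set $Z_I\cup T^M$ has three points exactly in the copies indexed by $H\cup M$, so Lemma \ref{lem:rigid} gives
\begin{equation}\label{eq:one}
f(M)=1\qquad\text{if }|H|+|M|\le b.
\end{equation}

Let $\mathcal Y$ be the collection of small sets $Y$ such that $Z_I\subseteq Y\subseteq Z_I\cup T'\cup\bigcup_{i\in G}V_i$ and $\beta(Y)$ agrees with $\tau_\pi$ on $T'$.
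It does not depend on the pairs $T_i$ with $i\in G$.
For $Y\in\mathcal Y$ and $i\in G$, let $p_i(Y)$ be the probability that $Y\cap V_i\subseteq S_i$ and $\beta(Y)$ equals $\sigma_i$ on both points of $T_i$.
Let $r_i(Y)=1$ if $Y\cap V_i=\{x_i\}$, and $r_i(Y)=0$ otherwise.
For a fixed $Y$ the function $\beta(Y)$ is fixed too, so the events belonging to different indices $i$ are independent.
Therefore
\[
f(M)=\sum_{Y\in\mathcal Y}\ \prod_{i\in M}p_i(Y)\prod_{i\in G\setminus M}r_i(Y).
\]
By Lemma \ref{lem:pentagon}, the numbers $q_i(Y)=p_i(Y)-r_i(Y)/5$ are nonnegative.
Substituting $p_i=q_i+r_i/5$ and expanding the products, we obtain
\[
f(M)=\sum_{N\subseteq M}a(N)\,(1/5)^{|M\setminus N|},\quad\text{where}\quad
a(N)=\sum_{Y\in\mathcal Y}\ \prod_{i\in N}q_i(Y)\prod_{i\in G\setminus N}r_i(Y)\ge0.
\]
Since $\sum_{N\subseteq M}(4/5)^{|N|}(1/5)^{|M\setminus N|}=1$, it follows from \eqref{eq:one} by induction on $|N|$ that $a(N)=(4/5)^{|N|}$ whenever $|H|+|N|\le b$.
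Dropping the other terms from the expansion of $f(G)$ proves \eqref{eq:term}.

It remains to add up these bounds.
By \eqref{eq:deficit} and \eqref{eq:term}, the total weight $(4/5)^{|N|}(1/5)^{|G\setminus N|}$ of those choices of $I$, $\pi$ and $N\subseteq G$ for which
\[
j=n-|H\cup N|\le t\qquad\text{and}\qquad k=|\{i:\pi_i\ne00\}|\le t
\]
is at least $1$.
Multiply each weight by $v^jw^k$ and sum over \emph{all} choices of $I$, $\pi$ and $N\subseteq G$.
This sum factors over the indices $i$, and the contributions of one index are listed in Table \ref{tab}.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
$i\in N$ & $i\in G\setminus N$ & $i\in H$ & $i\notin I$, $\pi_i=00$ & $i\notin I$, $\pi_i\ne00$\\ \hline
$4/5$ & $v/5$ & $3w$ & $v$ & $3vw$\\ \hline
\end{tabular}
\caption{The five possibilities for an index.}\label{tab}
\end{table}

Thus for all $0<v,w\le1$ we have
\[
1\le(vw)^{-t}\Bigl(\frac45+\frac65v+3w+3vw\Bigr)^n.
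\]
With $v=1/80$ and $w=1/200$, the right side is less than $16000^t\cdot0.831^n$.
This is a contradiction, as $n\ge53t$ and $0.831^{53}<1/18000$.
\end{proof}

We write $P(k)$ for the family of all functions on $k$ points.

\begin{cor}\label{cor:lower}
For every $d$ there is a family $\F$ with $\vc(\F)=d$ and $\ucs(\F)>\frac{159}{158}d-2$.
\end{cor}
\begin{proof}
For $d<316$ take $P(d)$.
Otherwise choose $t$ with $\lfloor d/158\rfloor-2\le t\le\lfloor d/158\rfloor$ so that $n=(d+t+1)/3$ is an integer.
Then $n\ge53t\ge0$, and Theorem \ref{thm:main} gives a family with $\vc(\F)=d$ and $\ucs(\F)=d+t+1$.
\end{proof}

\section{Upper bounds for all families}\label{sec:upper}

The proof above makes essential use of the absence of labels, so one might hope to push it to a superlinear bound without touching the labeled problem.
The next theorem rules this out.

\begin{thm}\label{thm:convert}
Let $k\ge1$.
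If $\F$ has a labeled compression scheme of size $k$ with $k$ bits of side information, then $\ucs(\F)\le250k$.
\end{thm}

We start from the usual scheme for unions of intervals, which keeps the points where the label changes.
If a sample has many changes, then its domain has many essentially different subsets that this scheme never keeps, and our choice among them can carry a message.
We use the Sauer--Shelah lemma \cite{Sa,Sh}, by which a family on $t$ points that shatters no $D$-element set has at most $\sum_{i<D}\binom ti$ members.
We also use the estimate $\sum_{i\le D}\binom ti\le(et/D)^D$ for $1\le D\le t$.

\begin{proof}
Put $D=7k$, $t=110k$ and $K=250k$.
On a set of size $D$ the labeled scheme has at most $(7e)^k4^k<2^D$ possible outputs, so no such set is shattered.
Fix a linear order on $B$, and use it to write functions as words.
For each $D$-element set $U\subseteq B$, fix a word $\varphi(U)\in\{0,1\}^D$ that is not a partial function of $\F$ on $U$.
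The \emph{type} of a set $Y=\{y_1<\dots<y_s\}$ consists of $s$ and of the map $J\mapsto\varphi(\{y_j:j\in J\})$ on the $D$-element sets $J\subseteq[s]$.
We refer to $j$ as the \emph{position} of $y_j$.
Call $Y$ \emph{free} if the alternating word $1010\ldots$ on $Y$ is not a partial function of $\F$.

If $Y$ is not free, let $\beta(Y)(x)$ be the parity of $|\{y\in Y:y\le x\}|$.
For free sets we define $\beta$ at random.
An \emph{instruction} consists of at most $k$ positions from $[K]$, a label for each of them, and a string of $k$ bits.
There are at most $(250e)^k4^k<2^{12k}$ instructions.
Assign a uniformly random instruction to each type, independently.
To decode a free set $Y$, take the instruction of its type, give the listed labels to the points of $Y$ in the listed positions, and apply the decoding map of the labeled scheme with the listed string.
If this does not make sense, return the constant $0$ function.

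Let $g$ be a sample with domain $S$.
Let $A$ be the set of points of $S$ whose label differs from that of their predecessor in $S$, where the first point is included if its label is $1$.
Then $A$ is not free and $\beta(A)$ extends $g$.
If $|A|\le K$, we keep $A$.

Suppose that $|A|>K$, and let $Q\subseteq S$ be the set of points retained by the labeled scheme.
Choose points $v_1<u_1<\dots<v_D<u_D$ in $S\setminus Q$, and let $U=\{u_1,\dots,u_D\}$.
At least $K$ pairs of consecutive points of $S$ have two different labels.
At most $30k$ of them contain a point of $Q$ or one of the $2D$ chosen points.
Among the others we can find $t$ disjoint pairs $P_1<\dots<P_t$.
A \emph{candidate} is a set
\[
Y=R\cup\{z_1,\dots,z_t\}\qquad(z_j\in P_j),
\]
where $R$ is a fixed set consisting of $Q$, $U$ and some of the points $v_j$.
Each pair is consecutive in $S$, so the position of any point of $R$, and that of $z_j$, is the same in all the $2^t$ candidates.
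Including $v_j$ in $R$ changes the parity of the position of $u_j$, and does not affect $u_1,\dots,u_{j-1}$.
So we can choose $R$ in such a way that the alternating word on every candidate restricts to $\varphi(U)$ on $U$.
Then all candidates are free and have at most $K$ points.
Moreover, there is a single \emph{correct} instruction which, applied to any candidate, reproduces the output of the labeled scheme on $g$.

The word $g(z_1)\ldots g(z_t)$ determines the candidate.
For the candidates of a given type, these words shatter no $D$ coordinates, because on any $D$ coordinates they all avoid the word prescribed by the type.
Hence a type contains at most $(et/D)^D<2^{42k}$ candidates, and the candidates have at least $2^{68k}$ different types.
We say that $g$ \emph{fails} if none of these types receives the correct instruction.
This has probability at most $\exp(-2^{56k})$.

The number of samples is not bounded in terms of $k$, but the number of different failure events is.
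Indeed, the event that $g$ fails is determined by the type of $R\cup P_1\cup\dots\cup P_t$, the positions of the points of $R$ in this set, and the correct instruction.
This set has at most $K$ points, and $\binom KD\le(eK/D)^D<2^{49k}$.
So the number of events is at most
\[
(K+1)\cdot2^{D2^{49k}}\cdot2^K\cdot2^{12k}<\exp(2^{53k}).
\]
Thus for some assignment of the instructions no sample fails, and for each sample with $|A|>K$ we can keep a candidate whose type has the correct instruction.
\end{proof}

\begin{cor}
Every family satisfies $\lcs(\F)\le\ucs(\F)\le250\,\lcs(\F)$.
We have $u(d)=O(d^2\log^2d)$, and the following statements are equivalent.
\begin{itemize}
\item $u(d)=\Theta(d)$.
\item All families of VC-dimension $d$ have labeled schemes of size $O(d)$.
\item All families of VC-dimension $d$ have labeled schemes of size $O(d)$ with $O(d)$ bits of side information.
\end{itemize}
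\end{cor}
\begin{proof}
An unlabeled scheme gives a labeled scheme of the same size, and for size $0$ the two notions coincide.
The rest follows from Theorem \ref{thm:convert}, Corollary \ref{cor:lower} and the theorem of Cai et al.\ quoted in the introduction.
\end{proof}

\section{Further results}\label{sec:further}

The \emph{join} $\F*\G$ is defined on the disjoint union of the domains of $\F$ and $\G$, and consists of the functions whose two restrictions belong to $\F$ and $\G$, respectively.
The join of $n$ copies of $\F$ is denoted by $\F^{*n}$.
Under joins $\vc$ is additive and $\ucs$ is subadditive, so $\lim\ucs(\F^{*n})/n$ exists by Fekete's lemma.
P\'alv\"olgyi and Tardos \cite{PT} conjectured that this limit exceeds $2$ for $C_5$.
In fact, the gap disappears completely.
As $W_6^{*n}=\F(n,0)$, this also shows that the constant functions are needed in our construction.

\begin{prop}\label{prop:power}
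$\ucs(C_5^{*n})=\ucs(W_6^{*n})=2n$ for all sufficiently large $n$.
\end{prop}

Both proofs in this section build on an idea from the scheme for $W_6*P(1)$ in \cite{PT}: the points kept in one part of a join decide whether 0's or 1's are kept in another part.
This leaves many sets unused, and we decode those at random.

\begin{proof}
Both families have VC-dimension $2n$ and the first is a restriction of the second.
So it is enough to find a scheme of size $2n$ for $W_6^{*n}$ on $B=V_1\cup\dots\cup V_n$.

For $i\in[n]$ and $R\subseteq B\setminus V_i$ with $|R|\le2n-3$, call $L(i,R)=\{R\cup A:A\subseteq V_i\}$ a \emph{line}.
A line meets at most $64n$ lines, including itself.
Mark the lines independently with probability $1/(128n)$, and call a marked line \emph{active} if it meets no other marked line.
Active lines are disjoint, and each line is active with probability at least $1/(256n)$.
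Independently for each $Y\subseteq B$, we also draw a function $h_Y$ on $B$.
With probability $1/2$ it is a uniform member of $W_6^{*n}$.
Otherwise its values are independent, and each is $1$ with probability $0.6$.

A set that lies on no active line is decoded as its characteristic function.
A set $Y=R\cup A$ on the active line $L(i,R)$ is decoded as $h_Y$ if $A$ is a 1-triple, and as the characteristic function of $R\cup(V_i\setminus A)$ otherwise.

Let $g$ be a sample with domain $S$, let $m=|S|$, and let $X$ be the set of its 1's.
Suppose first that $|X|\le2n$.
If $X$ lies on no active line, we keep $X$.
If it lies on the active line $L(i,R)$, we keep $R$ and the 0's of $g$ in $V_i$.
There are at most three of the latter and they do not form a 1-triple, so we keep at most $2n$ points and the decoding is correct.

Now suppose that $|X|>2n$.
Then $A=X\cap V_i$ is a 1-triple for some $i$.
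There are at least $2^{\min(m,4n)-7}$ sets $R\subseteq S\setminus V_i$ with $|R|\le2n-3$.
Say that such an $R$ \emph{succeeds} if $L(i,R)$ is active and $h_{R\cup A}$ extends $g$; in this case we can keep $R\cup A$.
Let $p$ be the probability that $h_{R\cup A}$ extends $g$.
If $m\ge3.4n$, we use $2p\ge10^{-n}$ and $2^{3.4}>10.5$.
If $m<3.4n$, we use
\[
2^{m+1}p\ge1.2^{|X|}\,0.8^{m-|X|}\ge(1.2^2\cdot0.8^{1.4})^n>1.05^n.
\]
In both cases $p$ times the number of sets $R$ is at least $2^{-8}\,1.05^n$.
We can greedily select at least a $1/(64n)^2$ fraction of the sets $R$ so that no line meets two of the selected lines $L(i,R)$.
The selected sets succeed independently, so the probability that none of them does is $\exp(-\Omega(1.05^n/n^3))$.
There are at most $3^{6n}$ samples, and the union bound finishes the proof.
\end{proof}

It was also asked in \cite{PT} whether the gap of any family can be removed by joining it with a suitable $P(k)$.
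The answer is yes.

\begin{prop}\label{prop:cube}
For every family $\F$ and all sufficiently large $k$, we have $\ucs(\F*P(k))=\vc(\F)+k$.
\end{prop}
\begin{proof}
Only the upper bound needs a proof.
Let $B$ and $E$ be the domains of $\F$ and $P(k)$, and let $s=|B|$ and $d=\vc(\F)$.
For each $R\subseteq E$ with $|R|\le k-s$, choose a uniformly random function $z_R:B\to\{0,1\}$.
For larger $R$ let $z_R=0$.
For $A\subseteq B$, call $A\cup R$ \emph{free} if $(1-z_R)|_A$ is not a partial function of $\F$.
If $A\cup R$ is not free, decode it on $E$ as the characteristic function of $R$, and on $B$ as $z_R$ with its values on $A$ flipped.
Decode each free set as a uniformly random function on $B\cup E$ with at most $s$ zeros in $E$.
There are at most $2^s(k+1)^s$ such functions.
All random choices are independent.

Given a sample $g$, let $R$ be the set of its 1's in $E$, and let $A$ be the set of points of $B$ where $g$ is defined and differs from $z_R$.
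Then $A\cup R$ is not free and it is decoded as an extension of $g$, so we are done unless $|A|+|R|>d+k$.
In that case $|A|>d$, so $A$ is not shattered, and $|R|>k-s$, so every extension of $g$ has at most $s$ zeros in $E$.
There are at least $2^{k-s}$ sets $R'\subseteq R$ with $|R'|\le k-s$.
For each of them, independently, $A\cup R'$ is free and is decoded as an extension of $g$ with probability at least $4^{-s}(k+1)^{-s}$.
These sets have at most $k$ points.
The probability that some sample has no suitable $R'$ is at most $3^{s+k}\exp(-2^{k-3s}(k+1)^{-s})$, which is less than $1$ for large $k$.
\end{proof}

\begin{remark}
Another question in \cite{PT} is whether $\ucs(\F*\G)\ge\ucs(\F)+\ucs(\G)-1$ always holds.
By Corollary \ref{cor:lower} and Proposition \ref{prop:cube}, this fails with any constant in place of $1$.
\end{remark}

\subsubsection*{Summary of main open questions}

\begin{itemize}
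\item Is $u(d)/d$ bounded? If so, what is $\limsup u(d)/d$? We have no reason to think that $159/158$ is best possible.
\item Is there a family with $\lcs(\F)>\vc(\F)$? Our argument does not apply, since Lemma \ref{lem:rigid} has no labeled counterpart.
\item Is $\lim\ucs(\F^{*n})/n=\vc(\F)$ for every $\F$?
\end{itemize}

\end{document}
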